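\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\theenumi}

\newcommand\C{\mathbb C}
\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\IC{\mathrm{IC}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\tr{tr}

\begin{document}
\title{Semicanonical basis and conormal cycles\\ in types $B$, $D$, $E$ and $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The components of the Steinberg variety give two bases of the group algebra
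of a Weyl group, one through their fundamental classes and one through
constructible functions. Lusztig conjectured in 1997 that they agree, and
Geiss, Leclerc and Schröer stated the analogous conjecture for Dynkin
quivers. We disprove the first conjecture in types $B_3$ and $D_6$ and the
second in type $D_7$, and we express the discrepancy in every type by means
of the monodromy of vanishing cycles.
\end{abstract}

\section{Introduction}
Consider a connected complex reductive group $G$ with Weyl group $W$. The
irreducible components of its Steinberg variety are labelled by $W$, and
they produce a basis of $\mathbb Z[W]$ in two ways:
\begin{itemize}
\item
Kazhdan and Lusztig \cite{KazhdanLusztig} identify $\mathbb Z[W]$ with the
top Borel-Moore homology of the Steinberg variety. The fundamental classes of
the components, suitably signed, form what we call the conormal basis.
\item
Lusztig \cite{Lusztig97} realizes $\mathbb Z[W]$ as a convolution algebra of
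constructible functions on the same variety. For each component, exactly one
function in this algebra has generic value $1$ on it and generic value $0$ on
the others. These functions form the semicanonical basis.
\end{itemize}

Both bases also exist for the enveloping algebra $U(\mathfrak n)$ attached to
a Dynkin quiver, where the varieties of modules over the preprojective
algebra take the place of the Steinberg variety \cite{Lusztig91,Lusztig00}.
Lusztig conjectured that the two bases of $\mathbb Z[W]$ are the same
(\cite{Lusztig97}, 4.17). The conjecture for quivers is due to Geiss, Leclerc
and Schröer (\cite{GLS05}, sect.~1.5; see also \cite{DengXu}). It says that
the coefficients of the canonical basis on the semicanonical basis are the
signed multiplicities in the characteristic cycles of the simple perverse
sheaves.

There is some evidence for it. Geiss, Leclerc and Schröer found that the
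canonical and semicanonical bases first differ in type $A_5$ at the place
where Kashiwara and Saito \cite{KashiwaraSaito} had found a reducible singular
support. Deng and Xu \cite{DengXu} proved the conjecture for the quiver $A_2$.
Hennecart \cite{Hennecart} showed that the characteristic cycle map is
compatible with the products. We know of no earlier counterexample to either
conjecture.

\begin{main}
\begin{enumerate}
\item
If $G$ is of type $B_n$ with $n\geq3$, $D_n$ with $n\geq6$, $E_7$, $E_8$ or
$F_4$, then the semicanonical and conormal bases of $\mathbb Z[W]$ differ.
\item
For a quiver of type $D_n$ with $n\geq7$, $E_7$ or $E_8$, with any
orientation, the semicanonical and conormal bases of $U(\mathfrak n)$ differ.
\end{enumerate}
\end{main}

No rescaling of the basis vectors removes the difference. We also prove a
corrected statement, valid in all types (Theorem~\ref{th:Trace}): the
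multiplicity in the characteristic cycle is the dimension of a space of
vanishing cycles, and the coefficient on the semicanonical basis is the signed
trace of the monodromy on that space. We do not decide the conjectures in the
remaining types, and in particular not in type~$A$.

A similar comparison appears in the work of Baumann and Demarais
\cite{BaumannDemarais} on the Mirković-Vilonen basis for $\SL_2(\C)$. To
compare a basis of fundamental classes with another basis, they expand the same
product on both. On the geometric side each coefficient is an intersection
multiplicity, by \cite{BaumannGaussentLittelmann}, and they compute it at the
general point of a cycle in an explicit chart of a variety of galleries. The
conormal basis lends itself to this treatment. Indeed, in type $A$ the conormal
varieties of the Schubert cells are the Mirković-Vilonen cycles of weight zero
for $(\C^n)^{\otimes n}$, as one sees by attaching the lattice
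$(z-\xi)\,\C[z]^n$ to a strictly triangular matrix $\xi$. We expand
products of simple reflections, with Bott-Samelson varieties as varieties of
galleries. In type $B_3$ the multiplicity comes out equal to one, as in
\cite{BaumannDemarais}, but the chart has odd dimension, and this reverses a
sign.

Two ideas are borrowed. The search for a parity defect was suggested by
the one found on the Hilbert scheme of points of $\C^3$ in \cite{GGGL}. The
description of flags of submodules as quotients of a module with a generic
presentation is that of \cite{GLS12}, and the graded quiver with potential
that we use appears in \cite{HernandezLeclerc}; we prove what we need of it.

Sect.~\ref{se:LinAlg} is algebraic: starting from a triangulated Möbius band,
it constructs a preprojective module with an isolated flag of submodules.
Sect.~\ref{se:Bases} defines the two bases, proves the trace formula and
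derives a criterion for the bases to differ. The criterion is applied in
sect.~\ref{se:Geometry}. The counterexamples for Weyl groups do not depend on
sect.~\ref{se:LinAlg}.

\section{Linear algebra}
\label{se:LinAlg}
Let $\Gamma$ be a connected simply laced Dynkin diagram with Coxeter number
$h$. We write $i\sim j$ for adjacent vertices. The preprojective algebra
$\Lambda$ is generated by idempotents $e_i$ and arrows $\alpha_{ij}:i\to j$
for $i\sim j$, with the relations $\sum_{j\sim i}\alpha_{ji}\alpha_{ij}=0$.
(As $\Gamma$ is a tree, the customary signs can be absorbed in the arrows.)
Let $J$ be the ideal generated by the arrows. Each module $\Lambda e_i$ is
injective, and its socle is simple and spanned by the paths of length $h-2$;
see \cite{BrennerButlerKing}.

\subsection{Flags}
\label{ss:Flags}
We declare each vertex of $\Gamma$ odd or even, so that adjacent vertices have
opposite parities. A \emph{node} is a pair, written $i_k$, formed by a vertex
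$i$ and an integer $k\geq1$ of the same parity; $k$ is its degree. Spaces and
numbers indexed by a pair which is not a node are taken to be zero.

Let $\mathscr A$ be the category of graded $\Lambda[z]$-modules
$N=\bigoplus N_{i,k}$, the sum being over the nodes, where
$N_{i,k}\subset e_iN$ has degree $k$ and finite dimension. Here the arrows have
degree $-1$ and the central variable $z$ has degree $2$.

A \emph{flag} in a finite dimensional $\Lambda$-module $M$ is a family $K$ of
subspaces $K_{i,k}\subset e_iM$, indexed by the nodes, such that
$$K_{i,k}\subset K_{i,k+2},\qquad\alpha_{ij}(K_{i,k})\subset K_{j,k-1},\qquad
K_{i,k}=e_iM\ \text{ for large }k.$$
This amounts to a filtration of $M$ by submodules whose $k$-th quotient is
supported on the vertices with the parity of $k$. We view $K$ as an object of
$\mathscr A$, with $z$ acting by the inclusions. Then $\gr K=K/zK$ is a graded
$\Lambda$-module, and the family of integers $a_{i,k}=\dim(\gr K)_{i,k}$ is
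the \emph{type} of $K$.

Every flag in $M$ is contained in the \emph{maximal flag} $K^+(M)$, given by
$$K^+(M)_{i,k}=\{m\in e_iM\mid J^km=0\}.$$

To a graded $\Lambda$-module $L$ and a node $i_k$ we attach the mesh complex
\begin{equation}
\label{eq:Mesh}
L_{i,k+2}\longrightarrow\bigoplus_{j\sim i}L_{j,k+1}\longrightarrow L_{i,k}.
\end{equation}

\begin{lemma}
\label{le:Max}
Let $K$ be a flag in $M$. If the first map of each mesh complex of $\gr K$ is
injective, then $K=K^+(M)$.
\end{lemma}
\begin{proof}
Take $m\in K^+(M)_{i,l}$ and suppose that $m\notin K_{i,l}$. Then
$m\in K_{i,k}\setminus K_{i,k-2}$ for some $k\geq l+2$. By hypothesis, no
nonzero homogeneous element of $\gr K$ of degree at least $3$ is killed by
$J$. Hence $J^{k-2}m\neq0$, which contradicts $J^lm=0$.
\end{proof}

For a node $v=i_k$ with $k\leq h-1$, set $V_v=\Lambda e_i/J^ke_i$, and grade
it by placing the paths of length $l$ in degree $k-l$. The mesh complexes only
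involve positive degrees, so they are the same for $V_v$ and for
$\Lambda e_i$. Their homology groups are thus graded pieces of the socle of
$\Lambda e_i$, of $\Ext^1_\Lambda(\Lambda/J,\Lambda e_i)=0$, and of the top of
$\Lambda e_i$. The socle lies in degree $k-h+2\leq1$. Therefore:
\begin{itemize}
\item[$(*)$]
The mesh complexes of $V_v$ have no homology, except for a one dimensional
cokernel at the node $v$.
\end{itemize}
By Lemma~\ref{le:Max}, the filtration of $V_v$ by the degree is its maximal
flag. So $K^+(V_v)=\C[z]\otimes V_v$, and for $N$ in $\mathscr A$ and any
$\Lambda$-module $M$ we have
\begin{equation}
\label{eq:Yoneda}
\Hom_{\mathscr A}(K^+(V_v),N)=N_v,\qquad\Hom_\Lambda(V_v,M)=K^+(M)_v.
\end{equation}
A nonzero homogeneous element of $\Lambda e_i$ generates a submodule which
contains the socle. It follows that the socle of $V_v$ is its component of
degree $1$. This is supported on odd vertices, so the injective envelope of
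$V_v$ is a sum of modules $V_{v'}$ with $v'$ of degree $h-1$.

\begin{lemma}
\label{le:Exact}
Let $0\to V'\to V\to M\to0$ be an exact sequence of $\Lambda$-modules, with
$V=\bigoplus V_v^{\oplus n_v}$ and $V'=\bigoplus V_v^{\oplus n'_v}$. Then
$$0\to K^+(V')\to K^+(V)\to K^+(M)\to0$$
is exact, $K^+(M)$ satisfies the hypothesis of Lemma~\ref{le:Max}, and its type
$a^+$ obeys
$$a^+_{i,k}-\sum_{j\sim i}a^+_{j,k+1}+a^+_{i,k+2}=n_v-n'_v
\qquad\text{for each node }v=i_k.$$
\end{lemma}
\begin{proof}
Let $K$ be the image in $M$ of the flag $K^+(V)$. Since $K^+(V')$ is the flag
induced by $K^+(V)$ on $V'$, the sequence $0\to K^+(V')\to K^+(V)\to K\to0$ is
exact and remains so after applying $\gr$. Now use $(*)$ and the long exact
sequence in homology: the first map of each mesh complex of $\gr K$ is
injective, whence $K=K^+(M)$. The formula expresses the additivity of the Euler
characteristic of \eqref{eq:Mesh}.
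\end{proof}

\subsection{A Möbius band}
\label{ss:Band}
In the rest of sect.~\ref{se:LinAlg}, $\Gamma$ is of type $D_n$ with $n\geq7$,
$E_7$ or $E_8$. Then $h\geq12$, and $\Gamma$ contains a diagram $D_6$, made of
a chain $\mathsf c\sim\mathsf r\sim\mathsf s\sim\mathsf t$ and two further
neighbors $\mathsf p$, $\mathsf q$ of $\mathsf c$. We take $\mathsf c$ even.
Let $\Sigma$ be the set of the $19$ nodes drawn below and let $d$ be its
indicator function. The picture shows all the maps $\alpha_{ij}$ and $z$
between nodes of $\Sigma$; there are $38$ of them.

\begin{center}
\begin{tikzpicture}[x=1.15cm,y=1.2cm,>=stealth]
\foreach \nm/\dg/\xx/\yy in {t/3/3/3,t/5/5/3,t/7/7/3,s/2/2/2,s/4/4/2,s/6/6/2,
  s/8/8/2,r/1/1/1,r/3/3/1,r/7/7/1,r/9/9/1,c/2/2/0,c/4/4/0,c/6/6/0,c/8/8/0,
  p/3/2.8/-1.3,p/5/4.4/-1.3,q/5/5.6/-1.3,q/7/7.2/-1.3}
  \node (\nm\dg) at (\xx,\yy) {$\mathsf{\nm}_{\dg}$};
\foreach \src/\tgt in {p3/c2,p3/p5,c6/p5,q5/c4,q5/q7,c8/q7,r7/c6,r9/c8,r9/s8,
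  r7/s6,s8/t7,t5/t7,s4/s6,t3/t5,t3/s2,s4/r3,s2/r1,c2/r1,c4/r3}
  \draw[->,very thick] (\src)--(\tgt);
\foreach \src/\tgt in {c4/p3,p5/c4,c4/c6,c6/q5,q7/c6,c6/c8,c8/r7,r7/r9,s8/r7,
  s6/s8,t7/s6,s6/t5,t5/s4,s4/t3,s2/s4,r3/s2,r1/r3,r3/c2,c2/c4}
  \draw[->] (\src)--(\tgt);
\end{tikzpicture}
\end{center}

The triangles $i_k\to i_{k+2}\to j_{k+1}\to i_k$ contained in $\Sigma$ are the
following, numbered by $n\in\mathbb Z/19\mathbb Z$ in reading order:
$$\begin{array}{ccccccc}
\mathsf c_2\mathsf c_4\mathsf p_3&\mathsf p_3\mathsf p_5\mathsf c_4&
\mathsf c_4\mathsf c_6\mathsf p_5&\mathsf c_4\mathsf c_6\mathsf q_5&
\mathsf q_5\mathsf q_7\mathsf c_6&\mathsf c_6\mathsf c_8\mathsf q_7&
\mathsf c_6\mathsf c_8\mathsf r_7\\
\mathsf r_7\mathsf r_9\mathsf c_8&\mathsf r_7\mathsf r_9\mathsf s_8&
\mathsf s_6\mathsf s_8\mathsf r_7&\mathsf s_6\mathsf s_8\mathsf t_7&
\mathsf t_5\mathsf t_7\mathsf s_6&\mathsf s_4\mathsf s_6\mathsf t_5&
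\mathsf t_3\mathsf t_5\mathsf s_4\\
\mathsf s_2\mathsf s_4\mathsf t_3&\mathsf s_2\mathsf s_4\mathsf r_3&
\mathsf r_1\mathsf r_3\mathsf s_2&\mathsf r_1\mathsf r_3\mathsf c_2&
\mathsf c_2\mathsf c_4\mathsf r_3.
\end{array}$$
The triangles $n$ and $n+1$ share an arrow $u_n$. The third arrow $b_n$ of the
triangle $n$, drawn thick, belongs to no other triangle.

Let $\mathscr R\subset\C^{38}$ be the scheme of the structures of an object of
$\mathscr A$ on $\bigoplus_{v\in\Sigma}\C$. We use the names of the arrows for
the coordinates.

\begin{lemma}
\label{le:Band}
On the open set where no $b_n$ vanishes, the ideal of $\mathscr R$ is generated
by the $u_n$. In particular, $\mathscr R$ is smooth of dimension $19$ there.
\end{lemma}
\begin{proof}
Let $\Omega$ be the sum of the products of the arrows around the triangles,
the triangle $i_ki_{k+2}j_{k+1}$ being counted with the sign $(-1)^k$. Up to
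sign, the preprojective relation from $i_{k+2}$ to $i_k$ is the derivative of
$\Omega$ with respect to $z:i_k\to i_{k+2}$. The relation
$z\alpha_{ij}=\alpha_{ij}z$ from $i_k$ to $j_{k+1}$ is its derivative with
respect to $\alpha_{ji}:j_{k+1}\to i_k$. Relations whose source or target is
outside $\Sigma$ are void. Thus $\mathscr R$ is the critical scheme of
$\Omega$.

After changing the signs of some $b_n$, we have $\Omega=\sum b_nu_{n-1}u_n$,
and the equations are
$$u_{n-1}u_n=0,\qquad b_nu_{n-1}+b_{n+1}u_{n+1}=0.$$
Apply the second one $19$ times, moving by steps of two. Each $b_n$ occurs once
in the numerator and once in the denominator, so $u_n=(-1)^{19}u_n$ modulo the
equations. Hence every $u_n$ lies in the ideal.
\end{proof}

\subsection{An isolated flag}

\begin{proposition}
\label{pr:Flag}
There is a $\Lambda$-module $M$ with the following properties, where $a^+$ is
the type of $K^+(M)$ and $a_{i,k}=a^+_{i,k}-d_{i,k}+d_{i,k-2}$.
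\begin{enumerate}
\item
\label{it:FlagA}
$\displaystyle\sum_{i_k\in\Sigma}\Bigl(a^+_{i,k}-\sum_{j\sim i}a^+_{j,k+1}
+a^+_{i,k+2}\Bigr)=0$.
\item
\label{it:FlagB}
Let $M'$ be a $\Lambda$-module on the same spaces $e_iM$ and let $K'$ be a flag
of type $a^+$ in $M'$. If $(M',K')$ is close enough to $(M,K^+(M))$ in the
classical topology, then $K'=K^+(M')$ and the variety of flags of type $a$ in
$M'$ has an isolated point.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $V=\bigoplus_{v\in\Sigma}V_v$ and let $\mathscr Q$ be the scheme of
quotients of $K^+(V)$ with dimension vector $d$. By \eqref{eq:Yoneda}, the open
subscheme where the $19$ generators have nonzero images is isomorphic to
$\mathscr R$. Lemma~\ref{le:Band} thus provides a point $N=K^+(V)/L$ at which
$\mathscr Q$ is smooth of dimension $19$.

The tangent space at this point is $\Hom_{\mathscr A}(L,N)$. The spaces $N_v$
for $v\in\Sigma$ are lines, so each element $l\in L_v$ defines a linear form
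$\psi\mapsto\psi(l)$ on the tangent space. These forms have no common zero
other than $\psi=0$. We can therefore choose $v_n\in\Sigma$ and
$l_n\in L_{v_n}$, for $1\leq n\leq19$, such that
\begin{equation}
\label{eq:Deriv}
\Hom_{\mathscr A}(L,N)\to\bigoplus_nN_{v_n},\qquad\psi\mapsto(\psi(l_n))_n
\end{equation}
is bijective.

By \eqref{eq:Yoneda}, the $l_n$ define a morphism from $V'=\bigoplus_nV_{v_n}$
to $V$. Let $V'\to E$ be an injective envelope and let $M$ be the cokernel of
the injective map $V'\to V\oplus E$. Lemma~\ref{le:Exact} gives an exact
sequence
$$0\to K^+(V')\xrightarrow{\ \varphi\ }K^+(V\oplus E)\to K^+(M)\to0.$$
The generators of $E$ have degree $h-1>9$, so their nodes are not in $\Sigma$.
Both $V$ and $V'$ have $19$ summands, and \ref{it:FlagA} follows from the
formula in Lemma~\ref{le:Exact}.

For the same reason, $\mathscr Q$ is also the scheme of quotients of
$K^+(V\oplus E)$ with dimension vector $d$. It carries a vector bundle of rank
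$19$, whose fiber at a quotient $N'$ is $\Hom_{\mathscr A}(K^+(V'),N')$. Any
morphism $\varphi':K^+(V')\to K^+(V\oplus E)$ defines a section of this
bundle, which vanishes exactly at the quotients of the cokernel of $\varphi'$.
The section defined by $\varphi$ vanishes at $N$, with derivative
\eqref{eq:Deriv} up to sign. By the implicit function theorem, the section
defined by any $\varphi'$ close to $\varphi$ has an isolated zero.

Now let $(M',K')$ be close to $(M,K^+(M))$. The hypothesis of
Lemma~\ref{le:Max} is an open condition, so $K'=K^+(M')$. The flags of type $a$
in $M'$ are then the kernels of the quotients of $K'$ with dimension vector
$d$. It remains to see that $K'$ is the cokernel of some $\varphi'$ close to
$\varphi$.

As $(M',K')$ varies, the spaces $K'_v$ form vector bundles. Only finitely many
of them matter, because $z$ is bijective in large degrees on all the objects
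involved. Extend the images of the generators of $K^+(V\oplus E)$ to local
continuous sections of these bundles. This gives morphisms
$K^+(V\oplus E)\to K'$, surjective near the base point, whose kernels again
form vector bundles. Extending in the same way the images of the generators of
$K^+(V')$, we get morphisms $\varphi'$ with values in these kernels. They vary
continuously and are equal to $\varphi$ at the base point. Near that point they
are injective, hence onto the kernels by a count of dimensions.
\end{proof}

\section{The two bases}
\label{se:Bases}
We treat Weyl groups and quivers together. In both settings a connected group
$H$ acts on a smooth variety $X$, with finitely many orbits and with connected
stabilizers. There is also a family of projective $H$-equivariant maps
$\pi:Y\to X$, with $Y$ smooth and connected, which we call \emph{standard}.

\subsection{Definitions}
\label{ss:Def}
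For a Weyl group, $H$ is a Borel subgroup $B_0$ of $G$ and $X$ is the flag
variety. A word $(s_{i_1},\ldots,s_{i_m})$ in the simple reflections defines
the Bott-Samelson variety $Y$ of galleries $(B_0,B_1,\ldots,B_m)$, in which the
Borel subgroups $B_{j-1}$ and $B_j$ lie in a common parabolic subgroup $P_j$ of
type $s_{i_j}$. The map $\pi$ returns $B_m$.

For a Dynkin quiver, $X$ is the space of representations on a fixed family of
vector spaces, one for each vertex, and $H$ is the product of their linear
groups. The variety $Y$ consists of the pairs formed by a representation and a
filtration by subrepresentations, whose successive quotients are each supported
at a prescribed vertex and have a prescribed dimension. The map $\pi$ forgets
the filtration.

Let $\mathscr F$ be the space of $H$-invariant functions $X\to\mathbb Q$. It is
spanned by the functions $\theta_\pi:x\mapsto\chi(\pi^{-1}(x))$, where $\chi$
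is the Euler characteristic. In the first setting, $\mathscr F$ is identified
with $\mathbb Q[W]$ in such a way that
$\theta_\pi=(1-s_{i_1})\cdots(1-s_{i_m})$. In the second, it is a weight space
of $U(\mathfrak n)$, and $\theta_\pi$ is a monomial in the divided powers of
the Chevalley generators.

For an orbit $O$, let $Z_O\subset T^*X$ be the closure of its conormal bundle.
The $Z_O$ have dimension $\dim X$. They are the irreducible components of the
fiber of the Steinberg variety over $B_0$ in the first setting, and of the
variety of $\Lambda$-modules in the second. For $(x,\xi)\in Z_O$, set
$$C_\pi(x,\xi)=\{y\in\pi^{-1}(x)\mid\xi\circ d\pi_y=0\}.$$

For a gallery, the image of $d\pi$ is the image in $T_xX$ of the sum of the Lie
algebras of the $P_j$. So $C_\pi(x,\xi)$ consists of the galleries ending at
$x$ such that $\xi$ lies in the nilradical of each of these Lie algebras. For a
quiver, $C_\pi(x,\xi)$ consists of the filtrations of the prescribed type by
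submodules of the $\Lambda$-module $(x,\xi)$ (\cite{Lusztig91}, sect.~13).

In both cases, $(x,\xi)\mapsto\chi(C_\pi(x,\xi))$ is by definition the
constructible function that represents $\theta_\pi$ in Lusztig's convolution
algebra \cite{Lusztig97,Lusztig00}. Write $C_{\pi,O}$ for $C_\pi(x,\xi)$ at a
general point of $Z_O$. The \emph{semicanonical basis} $(\sigma_O)$ of
$\mathscr F$ is thus characterized by the equations
\begin{equation}
\label{eq:Semi}
\theta_\pi=\sum_O\chi(C_{\pi,O})\,\sigma_O.
\end{equation}

The \emph{conormal basis} $(\kappa_O)$ is defined by asking that $\kappa_O$
have characteristic cycle $(-1)^{\dim O}[Z_O]$; in other words, $\kappa_O$ is
the local Euler obstruction of $\overline O$. For Weyl groups, Kashiwara and
Tanisaki \cite{KashiwaraTanisaki} proved that the characteristic cycle map is
$W$-equivariant, so up to the signs this is the basis of
\cite{KazhdanLusztig}. The two conjectures assert that $\sigma_O=\kappa_O$ for
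all~$O$.

\subsection{Change of basis}
Fix an orbit $O$ and a general point $(x,\xi)$ of $Z_O$. In particular
$x\in O$, and $(x,\xi)$ lies on no other $Z_{O'}$. Choose a small analytic
slice $S$ transversal to $O$ at $x$, and a holomorphic function $f$ on $S$ with
$f(x)=0$ and $df_x=\xi|_{T_xS}$. For a complex $\mathcal G$ constructible along
the orbits, the space of vanishing cycles is
$$\Phi_O(\mathcal G)=H^*\bigl(D,\,D\cap f^{-1}(\epsilon);\,\mathcal G\bigr),$$
where $D$ is a small ball around $x$ in $S$ and $\epsilon\neq0$ is much smaller
than its radius. Turning $\epsilon$ once around $0$ defines an automorphism $T$
of this space, functorial in $\mathcal G$.

We use two standard facts (see \cite{Schuermann}, chapters~5 and~6). First, the
function $\chi(\mathcal G)$ given by the Euler characteristics of the stalks
satisfies
\begin{equation}
\label{eq:Conormal}
\chi(\mathcal G)=\sum_O\chi(\Phi_O(\mathcal G))\,\kappa_O.
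\end{equation}
Second, if $\mathcal G$ is perverse, then $\Phi_O(\mathcal G)$ is concentrated
in degree $-\dim O$.

Let $\pi:Y\to X$ be standard. By equivariance, $Y_S=\pi^{-1}(S)$ is smooth of
dimension $\dim Y-\dim O$, and $C_{\pi,O}$ is the set of critical points of
$g=f\circ\pi:Y_S\to\C$ that lie in $\pi^{-1}(x)$. Let $\phi_g$ be the complex
of vanishing cycles of $g$, normalized so that its stalk at $y$ is the
cohomology of a small ball around $y$ relative to the Milnor fiber. This stalk
is zero unless $y$ is critical. Since $\pi$ is proper, there is an isomorphism
compatible with the monodromy
\begin{equation}
\label{eq:Proper}
\Phi_O(R\pi_*\C_Y)\cong H^*(C_{\pi,O},\phi_g).
\end{equation}

Let $\IC_O$ be the simple perverse sheaf attached to $O$ and set
$\beta_O=(-1)^{\dim O}\chi(\IC_O)$. These functions form the Kazhdan-Lusztig
basis, or the canonical basis, at $q=1$. In the next statement we forget the
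grading of $\Phi_O(\IC_{O'})$.

\begin{theorem}
\label{th:Trace}
For every orbit $O'$, we have
\begin{align*}
\beta_{O'}&=\sum_O(-1)^{\dim O'-\dim O}\,\dim\Phi_O(\IC_{O'})\;\kappa_O\\
&=\sum_O(-1)^{\dim O'-\dim O}\,\tr\bigl(T,\Phi_O(\IC_{O'})\bigr)\;\sigma_O.
\end{align*}
The two bases agree if and only if $T$ is unipotent on all the spaces
$\Phi_O(\IC_{O'})$.
\end{theorem}
\begin{proof}
The first equality is \eqref{eq:Conormal}. For the second, denote by
$\lambda_O(\mathcal G)$ the alternating sum of the traces of $T$ on the graded
pieces of $\Phi_O(\mathcal G)$.

A theorem of A'Campo \cite{ACampo} states that at any critical point of a
holomorphic function on a manifold, isolated or not, the monodromy of the
Milnor fiber has Lefschetz number zero. (If the function is locally constant,
the Milnor fiber is empty.) So the alternating trace of $T$ on the stalk of
$\phi_g$ is $1$ at every point of $C_{\pi,O}$.

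Split the cohomology sheaves of $\phi_g$ into generalized eigensheaves for $T$.
These are constructible on the compact variety $C_{\pi,O}$, so the Euler
characteristic of each is the integral of its rank with respect to $\chi$.
Weighting by the eigenvalues and using \eqref{eq:Proper}, we obtain
$$\lambda_O(R\pi_*\C_Y)=\chi(C_{\pi,O}).$$
By \eqref{eq:Semi}, the identity
$\chi(\mathcal G)=\sum_O\lambda_O(\mathcal G)\,\sigma_O$ therefore holds for
$\mathcal G=R\pi_*\C_Y$.

By the decomposition theorem and the connectedness of the stabilizers,
$R\pi_*\C_Y$ is a direct sum of shifts of sheaves $\IC_{O'}$. The functions
$\chi(\IC_{O'})$ form a basis of $\mathscr F$ and the $\theta_\pi$ span
$\mathscr F$. The identity thus extends by linearity to
$\mathcal G=\IC_{O'}$, which gives the second equality.

The spanning property also shows that each $\IC_{O'}$ occurs in some
$R\pi_*\C_Y$. The eigenvalues of $T$ on the stalks of $\phi_g$ are roots of
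unity, by the monodromy theorem, so the same is true on $\Phi_O(\IC_{O'})$.
Hence the trace equals the dimension only when all eigenvalues are $1$.
\end{proof}

Note that $\Phi_O(\IC_{O'})$ is zero unless $O\subset\overline{O'}$, and that
$\Phi_O(\IC_O)$ is a line on which $T=1$. Both expansions in the theorem are
thus unitriangular. So if the two bases agree up to scalars and relabelling,
then $\sigma_O=\kappa_O$ for all $O$.

\subsection{Isolated points}

\begin{proposition}
\label{pr:Criterion}
Let $\pi:Y\to X$ be standard, let $O$ be an orbit and set $r=\dim Y-\dim O$.
Suppose that $C_{\pi,O}$ has an isolated point $y$.
\begin{enumerate}
\item
The point $y$ is an isolated critical point of $g$. We denote by $\mu\geq1$ its
Milnor number, that is, the intersection multiplicity at $y$ of the graph of
$dg$ with the zero section of $T^*Y_S$.
\item
\label{it:CritB}
If $C_{\pi,O}=\{y\}$, then $\theta_\pi$ has coefficient $1$ on $\sigma_O$ and
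coefficient $(-1)^r\mu$ on $\kappa_O$.
\item
\label{it:CritC}
If $r$ is odd, then the two bases differ.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a complement $\mathfrak m$ to the stabilizer of $x$ in the Lie algebra
of $H$. For $x'\in S$ near $x$ we have
$T_{x'}X=T_{x'}S\oplus\mathfrak m\cdot x'$. Let $\xi'$ be the covector that
extends $df_{x'}$ by zero on the second summand. If $y'\in\pi^{-1}(x')$ is
critical for $g$, then $\xi'$ kills the image of $d\pi_{y'}$, so it is conormal
to the orbit of $x'$. But $(x',\xi')$ is close to $(x,\xi)$, which lies on no
$Z_{O'}$ other than $Z_O$. Hence $x'\in O\cap S=\{x\}$. This proves (i).

The stalk of $\phi_g$ at $y$ is then concentrated in degree $r$ and has
dimension $\mu$. With \eqref{eq:Semi}, \eqref{eq:Conormal} and
\eqref{eq:Proper}, this gives \ref{it:CritB}.

In general this stalk is a $T$-stable direct summand of
$\Phi_O(R\pi_*\C_Y)$, by \eqref{eq:Proper}, and A'Campo's theorem shows that
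$T$ has trace $(-1)^r$ on it. If $r$ is odd, $T$ is not unipotent on
$\Phi_O(R\pi_*\C_Y)$. By the decomposition theorem it is not unipotent on some
$\Phi_O(\IC_{O'})$, and Theorem~\ref{th:Trace} yields \ref{it:CritC}.
\end{proof}

\section{Geometry}
\label{se:Geometry}
We now exhibit three situations where Proposition~\ref{pr:Criterion} applies
with $r$ odd.

\subsection{Notation for orthogonal groups}
We give $\C^7$ the basis $e_0,e_{\pm1},e_{\pm2},e_{\pm3}$ and $\C^{12}$ the
basis $e_{\pm1},\ldots,e_{\pm6}$, with the symmetric form
$(e_i,e_j)=\delta_{i,-j}$. Angle brackets denote linear spans. The orthogonal
Lie algebra is spanned by the maps
$$u\wedge v:\ m\mapsto(v,m)\,u-(u,m)\,v,$$
and we identify it with its dual by half the trace form.

A point of $X$ is an isotropic flag $F_1\subset F_2\subset F_3$ in $\C^7$, or
$F_1\subset\cdots\subset F_5$ in $\C^{12}$. We record a flag by a list of
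vectors whose first $i$ terms span $F_i$, and $B_0$ is the stabilizer of
$(e_1,e_2,\ldots)$. A step $s_i$ of a gallery changes only $F_i$, with one
exception: in type $D_6$ we treat $s_5s_6$ as a single step, which changes only
$F_5$.

We write $w$ for the orbit labelled by $w\in W$ and take for $x$ its coordinate
flag. Then $\xi$ is a general element in the intersection of the nilradicals
attached to $B_0$ and to $x$. By sect.~\ref{ss:Def}, a gallery ending at $x$
belongs to $C_{\pi,w}$ if and only if at each step, the subspaces
$0=U_0\subset U_1\subset\cdots\subset U_p$ that the step must preserve satisfy
\begin{equation}
\label{eq:Step}
\xi(U_i)\subset U_{i-1}\quad(1\leq i\leq p),\qquad\xi(U_p^\perp)\subset U_p.
\end{equation}

\subsection{Type $B_3$}
\label{ss:B3}

\begin{proposition}
\label{pr:B3}
Let $G=\SO_7(\C)$, let $\pi$ be defined by the word
$(s_3,s_2,s_1,s_3,s_2,s_3)$ and let $w=s_3s_2s_3$. Then $C_{\pi,w}$ is a point
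and $r=3$. The element $\theta_\pi$ has coefficient $1$ on $\sigma_w$ and
coefficient $-1$ on $\kappa_w$.
\end{proposition}
\begin{proof}
Here $x=(e_1,e_{-3},e_{-2})$. With $U=\langle e_0,e_{\pm2},e_{\pm3}\rangle$, we
have
$$\xi=e_1\wedge k+\gamma\,e_2\wedge e_{-3},$$
where $k\in U$ and $\gamma\in\C$ are general. A gallery is a sequence
$$(F_1,F_2,F_3),\ (F_1,F_2,A),\ (F_1,P,A),\ (L,P,A),\ (L,P,A'),\ (L,P',A'),\
(L,P',A''),$$
which starts at $(e_1,e_2,e_3)$.

Suppose that it ends at $x$. Then $L=\langle e_1\rangle$ and
$P=\langle e_1,p\rangle$ for an isotropic vector $p\in U$. Since $A$ contains
$e_2$ and $A'$ contains $e_{-3}$, the vector $p$ is orthogonal to both. So
$p\in\langle e_2,e_{-3},e_0\rangle$, and isotropy forces
$p\in\langle e_2,e_{-3}\rangle$. At the step $s_1$, condition \eqref{eq:Step}
demands $\xi(P)=0$, that is, $(k,p)=0$. Thus we may take
$$p=e_2+v_0e_{-3},\qquad v_0=-(k,e_2)/(k,e_{-3})\neq0,$$
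and then $A=A'=\langle e_1,e_2,e_{-3}\rangle$. The gallery is determined.

It does satisfy \eqref{eq:Step}. For the steps $s_1$ and $s_2$, this follows
from $\xi(P)=0$ and $\xi(A^\perp)\subset\langle e_1\rangle$. Each step $s_3$
preserves a plane $\Pi=\langle e_1,p_1\rangle$ with
$p_1\in\langle e_2,e_{-3}\rangle$. Writing
$e_2\wedge e_{-3}=p_1\wedge p_2$, we see that $\xi(\Pi^\perp)\subset\Pi$. So
$C_{\pi,w}$ is a point, and $r=6-3=3$.

We compute the multiplicity in a chart. Take for $S$ the set of flags
$$\exp(\eta\wedge e_{-1})\cdot(e_1,\ e_{-3}+\zeta e_{-2},\ e_{-2})$$
with $(\eta,\zeta)\in U\times\C$ small, and take $f=(k,\eta)-\gamma\zeta$. For
$(t,u,v)$ near $(0,0,v_0)$, set
$$m=e_{-3}+ue_0-\tfrac12u^2e_3,\qquad p=e_2+vm,\qquad
q=e_{-3}+\tfrac12vu^2e_{-2}.$$
The subspaces
$$A=\langle e_1,e_2,m\rangle,\quad P=\langle e_1,p\rangle,\quad
L=\langle e_1+tp\rangle,\quad A'=\langle e_1,p,q\rangle$$
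are isotropic and define a gallery which ends at the point
$(\eta,\zeta)=(tp,\frac12vu^2)$ of $S$. One reads $u$, $v$ and $t$ from $A$,
$P$ and $L$, so they are local coordinates on the threefold $Y_S$. In these
coordinates
$$g=t\,(k,p)-\tfrac12\gamma\,v\,u^2.$$
The functions $t$, $(k,p)$ and $u$ form a system of parameters at
$(0,0,v_0)$, and $v$ is invertible there. The critical point is thus
nondegenerate, so $\mu=1$, and Proposition~\ref{pr:Criterion}~\ref{it:CritB}
concludes.
\end{proof}

\subsection{Type $D_6$}
The square $u^2$ above comes from the anisotropic vector $e_0$. In type $D$,
the covector $\xi$ supplies a substitute for this vector.

\begin{proposition}
\label{pr:D6}
Let $G=\SO_{12}(\C)$, let $\pi$ be defined by the word
$$(s_5,s_6,\ s_4,s_3,\ s_2,s_1,s_2,\ s_4,s_3,\ s_5,s_6,\ s_4,s_3,\ s_5,s_6)$$
and let $w$ be the element with coordinate flag
$x=(e_2,e_1,e_{-5},e_4,e_{-3})$. Then $C_{\pi,w}$ is a point and $r=7$.
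\end{proposition}
\begin{proof}
Set $U=\langle e_{\pm3},\ldots,e_{\pm6}\rangle$ and
$I=\langle e_3,e_4,e_{-5}\rangle$. Listing the roots that are positive for both
flags, we find
$$\xi=e_1\wedge k_1+e_2\wedge k_2+\gamma\,e_1\wedge e_2+\bar\xi,\qquad
\bar\xi=\omega+e_4\wedge k_0,$$
with general $k_1,k_2\in U$, $\gamma\in\C$, $\omega\in\bigwedge^2I$ and
$k_0\in\langle e_6,e_{-6}\rangle$. There are $22$ parameters and $30$ positive
roots, so $w$ has length $8$ and $r=15-8=7$.

Consider a gallery ending at $x$. Its line $F_1$ changes once, from
$\langle e_1\rangle$ to $\langle e_2\rangle$, and this happens between the only
two steps $s_2$. So $F_2=\langle e_1,e_2\rangle$ throughout. We therefore view
$F_3$, $F_4$ and $F_5$ as a line, a plane and a three dimensional subspace of
$U\cong F_2^\perp/F_2$, and take orthogonals in $U$. The steps other than
$s_2,s_1,s_2$ produce in turn subspaces $A$, $P_1$, $\ell$, $P$, $\ell'$, $A'$,
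and then the three subspaces prescribed by $x$. They are subject to
$$\langle e_3,e_4\rangle\subset A,\quad\
\langle e_3\rangle+\ell\subset P_1\subset A,\quad\
\ell+\ell'\subset P\subset A\cap A',\quad\
\ell'\subset\langle e_4,e_{-5}\rangle\subset A'.$$

Suppose that \eqref{eq:Step} holds and let $l$ span $\ell$. The two steps $s_2$
give $\xi(l)\in\langle e_1\rangle\cap\langle e_2\rangle$, whence
$$(k_1,l)=(k_2,l)=0\quad\text{and}\quad\bar\xi(l)=0.$$
Since $l\in A\cap A'$, it is orthogonal to $I$. So $l=l_0+l_1$ with $l_0\in I$
and with $l_1\in\langle e_6,e_{-6}\rangle$ isotropic. Now
$\bar\xi(l)=(k_0,l_1)\,e_4$, and $k_0$ is orthogonal to neither $e_6$ nor
$e_{-6}$. Hence $l_1=0$, and $\ell=I\cap k_1^\perp\cap k_2^\perp$ is a general
line in $I$. It follows that $A=A'=I$ and $P_1=\langle e_3,l\rangle$.

At the middle step $s_5s_6$, we need $\bar\xi(P^\perp)\subset P$. As
$e_6\in P^\perp$ and $\bar\xi(e_6)$ is a nonzero multiple of $e_4$, we get
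$P=\langle e_4,l\rangle$, and then $\ell'=\langle e_4\rangle$. So there is at
most one such gallery.

Conversely, this gallery satisfies \eqref{eq:Step}. Indeed $\xi$ kills $e_1$,
$e_2$ and $l$, and we have $\bar\xi(I)=0$ and $\bar\xi(I^\perp)\subset I$; this
takes care of the steps $s_1,\ldots,s_4$. Each step $s_5s_6$ preserves a plane
$\Pi$ with $e_4\in\Pi\subset I$. Then $\bigwedge^2I=\Pi\wedge I$, so
$\bar\xi\in\Pi\wedge U$ and $\bar\xi(\Pi^\perp)\subset\Pi$.
\end{proof}

\subsection{Quivers}
Let $\Gamma$ be as in sect.~\ref{ss:Band} and choose an orientation of it. Let
$M$, $a^+$ and $a$ be given by Proposition~\ref{pr:Flag}, and let $X$ be the
space of representations of the quiver on the spaces $e_iM$.

Vertices of equal parity are not adjacent. Ordering them arbitrarily, we refine
a flag in the sense of sect.~\ref{ss:Flags} to a filtration of the kind used in
sect.~\ref{ss:Def}. The types $a^+$ and $a$ thus define standard maps
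$\pi^+:Y^+\to X$ and $\pi:Y\to X$.

\begin{lemma}
\label{le:Parity}
The integer $\dim Y-\dim Y^+$ is odd.
\end{lemma}
\begin{proof}
The variety $Y$ is a vector bundle over a product of flag varieties, and
$$\dim Y=\sum_i\sum_{l<k}a_{i,k}\,a_{i,l}
+\sum_{i\to j}\sum_{l<k}a_{i,k}\,a_{j,l},$$
where $i\to j$ runs over the arrows of the chosen orientation. The same holds
for $Y^+$ with $a^+$. Substituting $a_{i,k}=a^+_{i,k}-d_{i,k}+d_{i,k-2}$ and
summing by parts gives
\begin{align*}
\dim Y-\dim Y^+={}&\sum_{i,k}d_{i,k}\bigl(a^+_{i,k}-a^+_{i,k+2}\bigr)
+\sum_{i\to j}\sum_k\bigl(d_{i,k}\,a^+_{j,k+1}-d_{j,k}\,a^+_{i,k+1}\bigr)\\
&+\sum_{i,k}d_{i,k}\bigl(d_{i,k+2}-d_{i,k}\bigr)
+\sum_{i\to j}\sum_kd_{i,k}\bigl(d_{j,k-1}-d_{j,k+1}\bigr).
\end{align*}
Modulo $2$, the first line is the sum in
Proposition~\ref{pr:Flag}~\ref{it:FlagA}, so it is even. The second line counts
with signs the $19$ nodes and the $38$ arrows of the picture in
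sect.~\ref{ss:Band}, each once, so it is odd.
\end{proof}

\begin{proposition}
\label{pr:Quiver}
There is an orbit $O\subset X$ such that both $C_{\pi^+,O}$ and $C_{\pi,O}$
have an isolated point.
\end{proposition}
\begin{proof}
The pairs $(M',K')$ formed by a $\Lambda$-module and a flag of type $a^+$ make
up the subvariety
$$\{(y,\xi)\in Y^+\times_XT^*X\mid\xi\circ d\pi^+_y=0\}.$$
It is locally cut out by $\dim Y^+$ equations in a smooth variety of dimension
$\dim Y^++\dim X$. An irreducible component $\widetilde Z$ through
$(M,K^+(M))$ therefore has dimension at least $\dim X$.

By Proposition~\ref{pr:Flag}~\ref{it:FlagB}, the proper map
$(M',K')\mapsto M'$ is injective near this point. The image of $\widetilde Z$
is thus closed and irreducible of dimension at least $\dim X$, so it is one of
the components $Z_O$. The pairs for which $M'$ is general in $Z_O$ are dense in
$\widetilde Z$, and we pick one close enough to $(M,K^+(M))$. Then $K'$ is the
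maximal flag of $M'$, hence its only flag of type $a^+$. Moreover the variety
of flags of type $a$ in $M'$ has an isolated point, again by
Proposition~\ref{pr:Flag}~\ref{it:FlagB}.
\end{proof}

\subsection{End of the proof}
Each Dynkin diagram in part~(i) of the theorem in the introduction contains a
subdiagram of type $B_3$ or $D_6$. Take the word and the element $w$ of
Proposition~\ref{pr:B3} or Proposition~\ref{pr:D6} in the corresponding
parabolic subgroup of $W$. The map $\pi$ then factors through the flag variety
of the Levi subgroup. So $C_\pi(x,\xi)$ depends only on the restriction of
$\xi$ to this subvariety, and this restriction is a general conormal vector.
Hence $C_{\pi,w}$ is still a point and $r$ is unchanged. By
Proposition~\ref{pr:Criterion}~\ref{it:CritB}, the element $\theta_\pi$ has a
positive coefficient on $\sigma_w$ and a negative one on $\kappa_w$.

For part~(ii), take the orbit $O$ of Proposition~\ref{pr:Quiver}. By
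Lemma~\ref{le:Parity}, one of the integers $\dim Y-\dim O$ and
$\dim Y^+-\dim O$ is odd. Proposition~\ref{pr:Criterion}~\ref{it:CritC},
applied to the corresponding standard map, shows that the two bases differ.
This completes the proof of the theorem.

\begin{remark}
Theorem~\ref{th:Trace} preserves part of the conjectures. In absolute value,
the coefficient of $\beta_{O'}$ on $\sigma_O$ is at most the multiplicity of
$Z_O$ in the characteristic cycle of $\IC_{O'}$. In particular
$\beta_{O'}=\sigma_{O'}=\kappa_{O'}$ whenever this cycle is irreducible. Our
examples do not tell whether the inequality can be strict.
\end{remark}

\end{document}
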